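\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\nb}{\bar\nabla}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Fs}{\mathscr F}
\newcommand{\Mt}{\mathsf M}
\newcommand{\Tt}{\mathsf T}
\newcommand{\Et}{\mathsf E}
\newcommand{\ft}{\mathsf f}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sq}[1]{[\![#1]\!]}
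\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Dynamical relativistic liquid bodies in $H^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relativistic Euler equations for a liquid body in vacuum,
on a prescribed spacetime, are locally well posed in the sense of Hadamard
when the fluid variables and the free boundary lie in $H^s$ with $s\geq3$.
The entropy and the vorticity are unrestricted.
\end{abstract}

\maketitle

\section{Introduction}

A liquid body is bounded by a free surface on which the pressure vanishes
while the density does not. Oliynyk \cite[Theorem 7.1]{Ol} proved that, on a
prescribed spacetime and under the Taylor sign condition, relativistic liquid
bodies exist locally in time, with no loss of derivatives. His theorem concerns
barotropic fluids. At its lowest level of regularity it needs the velocity, the
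density and their first time derivatives in $H^4$, together with eight time
derivatives in $L^2$.

The main obstacle to lowering this regularity is the Taylor coefficient $a$,
the size of the pressure gradient at the surface. The natural energy contains
the surface integral of $a\psi^2$, where $\psi$ is a normal displacement, and
its time derivative is ordinarily estimated with a pointwise bound on the
material derivative $\pa_ta$. If the pressure lies in $H^3$, the trace theorem
places $\pa_ta$ only in $H^{1/2}$ of a two-dimensional surface. The curvature
of an $H^3$ surface need not be bounded either.

In this article we dispense with both pointwise bounds. Our result,
Theorem \ref{main}, says the following. \emph{Let $s\geq3$. If the initial
pressure, velocity, entropy and boundary are of class $H^s$, and the
compatibility and Taylor sign conditions hold, then there is a unique solution
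of class $H^s$. It depends continuously on the data, and it exists for a time
controlled by the $H^3$ norm.} The equation of state may depend on the entropy,
and the sound speed may take any value in $(0,1]$. The endpoint $s=3$ is
included. It is the least integer for which $H^s\subset C^1$.

Two observations drive the proof. First, although $\pa_ta$ is not bounded
pointwise, all second derivatives of $a$ are square integrable on the timelike
boundary. Second, this is enough to control surface waves, provided that their
energy is corrected frequency by frequency.

\subsection{Related and prior work}
For relativistic liquids with variable entropy, Trakhinin \cite{Tr} proved
existence on Minkowski space for a domain bounded by a graph, with a loss of
seven derivatives, and outlined an extension to curved spacetimes. After
\cite{Ol}, Miao, Shahshahani and Wu \cite{MSW} treated the hard phase model,
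and Ginsberg and Lindblad \cite{GL} treated barotropic liquids with sound speed
close to one in $H^r$, $r\geq10$. Self-gravitating barotropic bodies were
constructed at high regularity in \cite{MS,HHM}. We do not consider the coupling
to the Einstein equations.

The non-relativistic theory of compressible liquids goes back to Lindblad
\cite{Li}; see also \cite{CHS,GLL}. The closest result to ours, and to our
knowledge the one of lowest regularity, is due to T.~Luo and R.~Zhang
\cite{LZ}. They prove Hadamard well-posedness for a non-relativistic barotropic
liquid when $s>3$, the velocity and the boundary lie in $H^s$, the enthalpy
lies in $H^{s+1/2}$, and the divergence of the velocity lies in $H^{s-1/2}$.
The extra half derivative is what bounds $\pa_ta$ in their work.
Theorem \ref{main} also covers the non-relativistic equations, where it removes
this half derivative from the hypotheses and reaches $s=3$. For incompressible
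liquids the sharp range is $s>5/2$ \cite{IPTT}. We make no claim about
compressible liquids with $5/2<s<3$.

We use several known ideas. The good unknown is due to Alinhac \cite{Al}. The
tangential projection of derivatives of the pressure comes from Christodoulou
and Lindblad \cite{CL}, and the Leibniz formula for the Dirichlet--Neumann
operator from Shatah and Zeng \cite{SZ}. Our boundary estimate for the pressure
is a version of the hidden regularity of \cite{LLT}. Frequency dependent
smoothing of a coefficient originates in \cite{CDS}, and our corrected energy
is adapted from Tarama's energy for wave equations with Zygmund coefficients
\cite{Ta,CDFM}. Smooth solutions are obtained from the Nash--Moser theorem, as
in \cite{Li,Tr}. The passage to rough solutions uses Tao's frequency envelopes
in the manner of \cite{IT,IPTT}. The uniqueness proof combines an Eulerian
distance, similar to those in \cite{IPTT,LZ}, with Yudovich's argument
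\cite{Yu}.

\subsection{Initial boundary value problem for relativistic liquid bodies}
Let $g$ be a smooth Lorentzian metric on an open subset of $\R\times\R^3$, with
coordinates $(t,x)$ and spacelike level sets of $t$. We specify the equation of
state by giving the enthalpy per particle $h(p,S)>0$ as a smooth function of
the pressure and the entropy, on an open subset of $\R^2$ that meets $\{p=0\}$.
The number density, the energy density and the sound speed are then given by
\begin{equation}\label{eos}
\mathsf n=\frac1{h_p},\qquad \rho=\mathsf nh-p,\qquad
c_s^2=-\frac{h_p^2}{hh_{pp}},
\end{equation}
and we assume that $\mathsf n>0$ and $0<c_s^2\leq1$. The barotropic liquids of
\cite{Ol} correspond to $h=\exp\int_0^p(\rho(q)+q)^{-1}dq$.

Let $u$ be the future pointing unit four-velocity and
$T^{\mu\nu}=(\rho+p)u^\mu u^\nu+pg^{\mu\nu}$. Given a bounded domain $\Omega_0$
and the values of $(p,u,S)$ on it, we seek domains $\Omega_t$ and fields
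satisfying
\begin{align}
&\nabla^g_\mu T^{\mu\nu}=0,\quad\nabla^g_\mu(\mathsf nu^\mu)=0,\quad
u^\mu\pa_\mu S=0&&\text{in }\textstyle\bigcup_t\{t\}\times\Omega_t,\label{eul}\\
&p=0,\quad u\text{ is tangent to }\Sigma
&&\text{on }\Sigma=\textstyle\bigcup_t\{t\}\times\pa\Omega_t.\label{bc}
\end{align}
The \emph{Taylor sign condition} is the requirement that the outward normal
derivative of $p$ be strictly negative on the boundary.

\subsection{Overview}
Section \ref{prelim} contains our notation. In Section \ref{form} we write
\eqref{eul}--\eqref{bc} as a symmetric system on a fixed domain. We prove a
priori estimates for this system, with a forcing term, in Section \ref{apr}.
In Section \ref{reg} we smooth the data, and we absorb the resulting failure
of the compatibility conditions in a forcing term that acts only for a short
time. The main theorem is stated and proved in Section \ref{lwp}. The
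appendices hold the calculus inequalities and the linear theory. The estimate
for surface waves, on which the argument rests, is Lemma \ref{surf}.

\section{Preliminaries}\label{prelim}

\subsection{Indices and derivatives}
Latin tensor indices run from $1$ to $3$ and are moved with the Euclidean
metric. We split $Y\in\R^4$ as $(Y_0,Y')$ with $Y'=(Y_j)$. We fix a smooth
bounded domain $\Omega\subset\R^3$ with coordinates $y$, boundary $\Gamma$ and
outward unit normal $\nu$. The operators $D$, $\Div$ and $\curl$ refer to $y$,
and $\pa=(\pa_t,D)$. The letter $Z$ denotes any member of a fixed finite family
of smooth vector fields on $\overline\Omega$ that are tangent to $\Gamma$ and
span the tangent spaces of $\Gamma$ and of the open set $\Omega$. We write
$\bar Z$ for either $\pa_t$ or some $Z$. We fix $\theta\in C^\infty(\R)$ equal
to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Norms}
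The norms of $H^r(\Omega)$ and $H^r(\Gamma)$ are $\|\cdot\|_r$ and $|\cdot|_r$,
and $H^{-1}(\Omega)$ is the dual of $H^1_0(\Omega)$. We write $|\cdot|_{L^q}$
for the norm of $L^q(\Gamma)$ and $\ip\cdot\cdot$ for the inner product of
$L^2(\Gamma)$. At each time we set
\[
\tn u_k=\sum_{j=0}^k\|\pa_t^ju\|_{k-j}.
\]
All constants may depend on $\Omega$, on the Sobolev indices, and on the
functions $M$ and $F$ introduced below.

\section{The Lagrangian formulation}\label{form}

\subsection{Symmetric form}
Put $v^i=u^i/u^0$, $W=(p,v)$ and $L(\nabla)W=(\nabla\cdot v,\nabla p)$, where
$\nabla_i=\pa/\pa x^i$. Let $\Oc$ be the open set of $(t,x,S,W)$ for which $g$
and $h$ are defined and $(1,v)$ is timelike.

\begin{lem}\label{symlem}
For $C^1$ fields, \eqref{eul} is equivalent to
\begin{equation}\label{sym}
M(\pa_t+v\cdot\nabla)W+L(\nabla)W=F,\qquad(\pa_t+v\cdot\nabla)S=0,
\end{equation}
where $M$ and $F$ are smooth on $\Oc$ and $M$ is symmetric and positive
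definite.
\end{lem}

\begin{proof}
Let $\sigma=1/u^0=(-g_{00}-2g_{0i}v^i-g_{ij}v^iv^j)^{1/2}$ and $\ell=-h\sigma$.
Then $\ell_p=-\sigma/\mathsf n$ and $\ell_{v^i}=hg_{i\mu}u^\mu$. Given the last
two equations in \eqref{eul}, the first reads
$\mathsf nu^\nu\nabla^g_\nu(hu_\mu)+\pa_\mu p=0$. Its contraction with $u^\mu$
vanishes, so it is equivalent to its spatial components. With
$D_t=\pa_t+v\cdot\nabla$, particle conservation and these components become
\[
\frac{\mathsf n}\sigma D_t\ell_p+\nabla\cdot v=-D_t\log\sqrt{|\det g|},\qquad
\frac{\mathsf n}\sigma D_t\ell_{v^i}+\nabla_ip
=\tfrac12\mathsf nhu^\mu u^\nu\nabla_ig_{\mu\nu}.
\]
This is \eqref{sym} with $M=(\mathsf n/\sigma)\ell_{WW}$. In a frame
orthonormal for $g_{ij}$ we have $\sigma^2=\alpha^2-|z|^2$, where $\alpha$ is
the lapse and $z$ is $v$ plus the shift. Hence
$\ell_{vv}=h\sigma^{-1}(1+\sigma^{-2}z\otimes z)>0$ and, by \eqref{eos},
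\[
\ell_{pp}-\ell_{pv}\ell_{vv}^{-1}\ell_{vp}
=\frac{\sigma h_p^2}h\Bigl(\frac1{c_s^2}-\frac{|z|^2}{\alpha^2}\Bigr)>0.\qedhere
\]
\end{proof}

From now on we use only the conclusion of this lemma. We write
$M=\bigl(\begin{smallmatrix}\mu&m^{\top}\\m&H\end{smallmatrix}\bigr)$ with
$H=(H_{ij})$, and we denote the entries of $H^{-1}$ by $H^{ij}$.

\subsection{Lagrangian coordinates}
Let $\eta(t):\Omega\to\Omega_t$ be the flow of $v$. We regard all fields as
functions of $(t,y)$, so that $\pa_t$ is now the material derivative, and we
put $\Uc=(\eta,S,W)$. With $A=(D\eta)^{-1}$ and $J=\det D\eta$, the Eulerian
derivatives are the commuting operators
\[
\nabla_i=A^a_i\pa_a,\qquad\nabla_0=\pa_t-v\cdot\nabla,\qquad\nb=(\nabla_0,\nabla).
\]
On $\Gamma$ we define
\[
N_i=JA^a_i\nu_a,\quad\gamma=|N|^{-1},\quad n=\gamma N,\quad
\Pi=1-n\otimes n,\quad\delta=\Pi\nabla,\quad a=-n\cdot\nabla p.
\]
The vector fields $\delta_i$ are tangent to $\Gamma$, and $Z=Z\eta\cdot\delta$
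there. We recall the identities
\begin{equation}\label{ids}
\pa_a(JA^a_i)=0,\qquad[\pa_t,\nabla_i]=-\nabla_iv^j\nabla_j,\qquad
\pa_tN_i=N_i\nabla\cdot v-N_j\nabla_iv^j.
\end{equation}

\begin{Def}
We call $\Uc$ \emph{$c_*$-nondegenerate} at a given time if $J>0$,
$|\eta(y)-\eta(\tilde y)|\geq c_*|y-\tilde y|$, $a\geq c_*$, and the values of
$(t,\Uc)$ have norm at most $1/c_*$ and distance at least $c_*$ from the
complement of $\Oc$. A $C^1$ map $\Uc$ on $[0,T]\times\overline\Omega$ is
\emph{admissible} if it is $c_*$-nondegenerate throughout for some $c_*>0$, and
\[
\pa_t\eta=v,\qquad\pa_tS=0,\qquad p|_\Gamma=0.
\]
\end{Def}

For admissible maps, $\nabla p=-an$ on $\Gamma$. Solving
\eqref{eul}--\eqref{bc} under the Taylor sign condition amounts to finding an
admissible solution of
\begin{equation}\label{P}
\Pc(\Uc):=M\pa_tW+L(\nabla)W-F=f
\end{equation}
with $f=0$. In the rest of this section, $\Uc$ is smooth and admissible and $f$
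is defined by \eqref{P}. The symbol $\Phi$ denotes a smooth, possibly tensor
valued, function of $(t,y,\Uc,\pa\Uc)$ that may change at each occurrence. For
example, $f=\Phi$, and $n$ and $\gamma$ are traces of such functions.

\subsection{Pressure and vorticity}
We differentiate the first component of \eqref{P} in time and eliminate
$\pa_tv$ with the other three. This gives
\begin{equation}\label{wave}
\Box p=\Phi+\Phi\,\pa f,\qquad
\Box=(\mu-H^{ij}m_im_j)\pa_t^2-2H^{ij}m_i\nabla_j\pa_t-H^{ij}\nabla_i\nabla_j,
\end{equation}
where the coefficient of $\pa_t^2$ is positive. We can also write
$\Box=\mathfrak g^{\alpha\beta}\nabla_\alpha\nabla_\beta+\Phi\nb$ with a
symmetric matrix $\mathfrak g=\mathfrak g(t,\Uc)$. On the conormal
$(-v\cdot n,n)$ of $\Sigma$, the form $\mathfrak g$ takes the value
$-H^{ij}n_in_j<0$. Taking the Eulerian curl of the last three components of
\eqref{P}, we find that
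\begin{equation}\label{vort}
\pa_t\omega=\Phi+\Phi\,\pa f,\qquad\omega_{ij}:=(M\nabla_iW)_j-(M\nabla_jW)_i.
\end{equation}

\subsection{Linearization}
Put $\Tt=\operatorname{diag}(1,J^{-1}D\eta)$ and $\Mt=J\Tt^\top M\Tt$. For an
$\R^4$-valued function $G$, let $U=(P,V)=\Tt^{-1}G$. By \eqref{ids},
\begin{equation}\label{piola}
\begin{gathered}
\pa_t(\Mt U)+L(D)U=J\Tt^\top(M\pa_tG+L(\nabla)G)+\Phi U,\\
P=G_0,\qquad V\cdot\nu=N\cdot G',\qquad(\Mt U)'=(D\eta)^\top(MG)'.
\end{gathered}
\end{equation}

A \emph{variation} is a smooth map $\dot\Uc=(X,\dot S,\dot W)$ with
$\pa_tX=\dot v$, $\pa_t\dot S=0$ and $\dot p|_\Gamma=0$. The corresponding
variation of $\nabla_i$ is $-\nabla_iX^j\nabla_j$. Hence the good unknown
$G=\dot W-X\cdot\nabla W$ and the normal displacement $\psi=N\cdot X$ satisfy
\begin{gather}
M\pa_tG+L(\nabla)G=\Pc'(\Uc)\dot\Uc-X\cdot\nabla f+\Phi\dot\Uc
\quad\text{in }\Omega,\label{lin}\\
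P=\gamma a\psi,\qquad\pa_t\psi=V\cdot\nu+\psi\nabla\cdot v
\quad\text{on }\Gamma.\label{linbc}
\end{gather}
The second identity in \eqref{linbc} uses only \eqref{ids} and
$\pa_tX=\dot v$. The first is equivalent to $\dot p|_\Gamma=0$.

\section{A priori estimates}\label{apr}

\subsection{Norms and coefficient estimates}
In this section $k\geq3$ is an integer, $k_-=\max\{3,k-1\}$, and $\Uc$ is
smooth, admissible and $c_*$-nondegenerate on $[0,T]$, where $T\leq1$. With
$f=\Pc(\Uc)$, we define
\begin{align*}
\Nc_k&=1+\tn\Uc_k+\sum_{j<k}|\delta^jn|_0,&
\Lc_k&=1+\|(\eta,S)\|_k+\sum_{|\alpha|<k}\|\pa^\alpha W\|_{3/4}+\tn f_{k-1},\\
\Hc_k&=\sum_{j\leq k}|\nb^jp|_0,&
\Rc_k&=\tn f_k+(1+\tn f_{k_-})\Nc_k.
\end{align*}
Constants denoted by $C$ depend on $c_*$ and $\sup_t\Nc_{k_-}$. When $k=3$,
constants denoted by $C_0$ depend only on $c_*$ and $\sup_t\Lc_3$. When
$k\geq4$ we make no distinction between $C_0$ and $C$. Since
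$H^{7/4}(\Omega)\subset L^\infty$, we have $|\Phi|\leq C_0$.

A \emph{monomial} is an expression $\Phi\prod_i\pa^{\alpha_i}\pa\Uc$ with all
$|\alpha_i|\geq1$. Its $i$th factor has \emph{weight} $|\alpha_i|$, and its own
weight is $\sum_i|\alpha_i|$.

\begin{lem}\label{mon}
Let $Q$ be a monomial of weight at most $k-1$.
\begin{enumerate}
\item[(i)] $\|Q\|_0\leq C\Nc_k$. In particular, $\Lc_k\leq C\Nc_k$.
\item[(ii)] If $Q$ contains no $k$th derivative of $W$, then
$\|Q\|_0\leq C_0\Lc_k$. We call such monomials \emph{lower order}.
\item[(iii)] If every factor has weight at most $k-2$, then $|Q|_0\leq C\Nc_k$.
\end{enumerate}
Moreover,
\begin{equation}\label{force}
\tn{\Phi\pa f}_{k-1}\leq C\Rc_k,\quad\tn{\Phi\pa f}_{k-2}\leq C_0\Lc_k,\quad
\tn{\nb w}_j\leq C_0\tn w_{j+1}\ \ (j\leq k-2).
\end{equation}
\end{lem}

\begin{proof}
A factor of weight $k-1$ is the only factor. In that case (i) and (ii) are
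clear, because $\tn{(\eta,S)}_k\lesssim\Lc_k$. A factor of weight at most $k-2$
has norm $\lesssim\Lc_k$ in $H^{3/4}(\Omega)\subset L^4(\Omega)$, and norm
$\lesssim\Nc_k$ in $H^{1/2}(\Gamma)\subset L^4(\Gamma)$. This settles $k=3$,
where there are at most two factors.

Let $k\geq4$. Factors of weight at most $k-4$ are bounded pointwise by $C$.
Those of weight $k-3$ have norm at most $C$ in $L^4(\Omega)$ and $L^4(\Gamma)$,
and norm $\lesssim\min\{\Lc_k,\Nc_k\}$ in $L^\infty$. If some factor has weight
$k-2$, there is at most one more, of weight one, and we use $L^4\cdot L^4$.
Otherwise at most three factors have weight $k-3$, and we use
$L^\infty\cdot L^4\cdot L^4$.

The bounds \eqref{force} follow from (i), (ii) and \eqref{alg}. For the second
one with $k=3$, we use instead that $\|\pa\Phi\|_{L^4(\Omega)}\leq C_0$.
\end{proof}

For an interval $I=[t_0,t_1]\subset[0,T]$ we set
\[
\varepsilon_I=|I|^{1/4}+\int_I\tn f_{k_-}\,dt,\qquad
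b_I=\int_I\tn f_k\,dt,\qquad\Nc_I=\sup_I\Nc_k.
\]
We consider only intervals with $\varepsilon_I\leq1$. On these,
$\int_I\Rc_k\leq b_I+\varepsilon_I\Nc_I$.

\subsection{Boundary regularity of the pressure}

\begin{prop}\label{hidden}
We have $\|\Hc_k\|_{L^2(I)}\leq C(\Nc_I+b_I)$. In particular,
$\|\Hc_{k_-}\|_{L^2(I)}\leq C$.
\end{prop}

\begin{proof}
By Lemma \ref{mon}(iii), only $\nb^kp$ has to be estimated.

\smallskip\noindent\underline{Tangential components:}
The vectors $\bar Z\bar\eta$, where $\bar\eta=(t,\eta)$, span $T\Sigma$. On
$\Gamma$, and modulo monomials covered by Lemma \ref{mon}(iii),
\[
0=\bar Z_1\cdots\bar Z_kp\equiv\nb^kp(\bar Z_1\bar\eta,\dots,\bar Z_k\bar\eta)
-a\,n\cdot\bar Z_1\cdots\bar Z_k\eta.
\]
If some $\bar Z_i$ is $\pa_t$, the last term consists of such monomials too.
If not, then $n\cdot Z_k\eta=0$ and $Z=Z\eta\cdot\delta$ give
\[
n\cdot Z_1\cdots Z_k\eta\equiv-(Z_1\cdots Z_{k-1}n)\cdot Z_k\eta
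\equiv\Phi\,\delta^{k-1}n.
\]
So the restriction $(\nb^kp)^\Sigma$ of $\nb^kp$ to $T\Sigma$ satisfies
$|(\nb^kp)^\Sigma|_0\leq C\Nc_k$.

\smallskip\noindent\underline{The remaining components:}
Let $\bar n$ be the Euclidean outward unit normal of $\Sigma$. Its
$C^{1/2}$ norm in $(t,y)$ is at most $C$. Given a small $\epsilon>0$, we can
therefore choose finitely many smooth cutoffs $\zeta(t,y)$, with
$\sum\zeta^2\geq1$ on $I\times\Gamma$, and for each of them a \emph{constant}
orthonormal basis $e_0,\dots,e_3$ of $\R^4$ with $|\bar n-e_3|\leq\epsilon$ on
$\Sigma\cap\operatorname{supp}\zeta$. Their number and their derivatives are
bounded by a constant $C_\epsilon$ that depends on $C$ and $\epsilon$.

Let $w$ be a component of $\nb^{k-1}p$ in this basis. By \eqref{wave} and
Lemma \ref{mon}, we have
$\|\mathfrak g^{\alpha\beta}\nabla_\alpha\nabla_\beta w\|_0\leq C\Rc_k$. For
$Y=\zeta^2e_3$, the Rellich identity reads
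\[
\nabla_\alpha\bigl(2\mathfrak g^{\alpha\beta}\nabla_\beta w\,Y\cdot\nb w
-Y^\alpha\mathfrak g(\nb w,\nb w)\bigr)
=2(\mathfrak g^{\alpha\beta}\nabla_\alpha\nabla_\beta w)\,Y\cdot\nb w
+O(C_\epsilon|\nb w|^2).
\]
On $\Sigma$, write $\nb w=\sigma\bar n+w^\Sigma$ with $w^\Sigma$ tangential.
The flux through $\Sigma$ is then
\[
\zeta^2\bigl(\sigma^2(e_3\cdot\bar n)\mathfrak g(\bar n,\bar n)
+O(|\sigma||w^\Sigma|+|w^\Sigma|^2)\bigr),
\]
where $\mathfrak g(\bar n,\bar n)\leq-1/C$. Integrating over the part of the
world tube above $I$, we obtain
\[
\int_\Sigma\zeta^2|\nb w|^2\leq C\int_\Sigma\zeta^2|w^\Sigma|^2
+C_\epsilon(\Nc_I+b_I)^2.
\]
Let $x_j$ be the integral over $\Sigma$, with weight $\zeta^2$, of the squares
of the components of $\nb^kp$ that have at most $j$ indices equal to $3$. Since
$|w^\Sigma|\lesssim\sum_{i\leq2}|e_i\cdot\nb w|+\epsilon|\nb w|$, we have shown
that
\[
x_{j+1}\leq Cx_j+C\epsilon^2x_k+C_\epsilon(\Nc_I+b_I)^2,\qquad0\leq j<k.
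\]
The first step gives $x_0\leq C\Nc_I^2+C\epsilon^2x_k$. We iterate, and then
take $\epsilon$ small enough to absorb $x_k$.
\end{proof}

On $\Gamma$ we have $a=|\nabla p|$ and
\[
\bar Z_1\bar Z_2\nabla p=\nb^2\nabla p(\bar Z_1\bar\eta,\bar Z_2\bar\eta)
+(\bar Z_1\bar Z_2\eta)\cdot\nabla\nabla p.
\]
The functions $\bar Z_1\bar Z_2\eta$ and $\nb\nabla p$ are bounded by $C$ in
$L^4(\Gamma)$. It follows that
\begin{equation}\label{kappa}
\kappa:=1+|a|_2+|\pa_t^2a|_0\leq C(1+\Hc_3),\qquad\int_I\kappa\,dt\leq C\varepsilon_I.
\end{equation}
By the trace theorem and Lemma \ref{mon}, we also have
\begin{equation}\label{coef}
\begin{aligned}
\|\Mt\|_2+|\gamma|_{3/2}+|a|_{5/4}+|\pa_ta|_0&\leq C_0,\\
\|\pa_t\Mt\|_2+|\pa_t\gamma|_{L^\infty}+|a|_{3/2}+|\pa_ta|_{L^4}&\leq C.
\end{aligned}
\end{equation}
Hence the results of Appendix \ref{LSW} apply, and the constants $C_0$ and $C$
that appear there are of the types defined above.

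\subsection{The surface system}
For each $\mathbf i=(i_1,\dots,i_k)$ let
$U_{\mathbf i}=\Tt^{-1}\nabla_{\mathbf i}W$. When $\nabla_{\mathbf i}$ is
commuted with \eqref{P}, the commutators are monomials of weight at most $k-1$.
By \eqref{piola} and Lemma \ref{mon},
\[
\|\pa_t(\Mt U_{\mathbf i})+L(D)U_{\mathbf i}\|_0\leq C\Rc_k.
\]
Lemma \ref{red} therefore provides tensors $\phi=(\phi_{\mathbf i})$ and
$\chi=(\chi_{\mathbf i})$ on $\Gamma$ such that
\begin{equation}\label{redk}
\begin{gathered}
N_l\nabla^kv^l=\Lambda\phi+\pa_t\chi+g_1,\qquad\pa_t\phi=-\nabla^kp+g_2,\\
|(\phi,\chi)|_{1/2}\leq C_0\|\nabla^kW\|_0,\qquad|(g_1,g_2)|_{1/2}\leq C\Rc_k.
\end{gathered}
\end{equation}
Let $\Pi^k$ denote the action of $\Pi$ on all $k$ indices, and put
\[
\tilde\psi=-\gamma^{-1}\delta^{k-1}n-\Pi^k\chi,\qquad\tilde\phi=\Pi^k\phi.
\]
We project only after passing to the boundary, and for this reason $\Pi$ need
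not be Lipschitz.

\begin{lem}\label{sys}
We have $\pa_t\tilde\psi=\Lambda\tilde\phi+\tilde g_1$ and
$\pa_t\tilde\phi=-\gamma a\tilde\psi+\tilde g_2$, where
\[
|\tilde g_1|_0+|\tilde g_2|_{1/2}\leq C(\Rc_k+\Hc_k+\Hc_{k_-}\Nc_k).
\]
\end{lem}

\begin{proof}
Applying $\delta^{k-1}$ to the boundary identities $\Pi\nabla p=0$ and
$|n|^2=1$ gives
\[
\Pi^k\nabla^kp=-a\,\delta^{k-1}n+e_2.
\]
Here $e_2$ is a sum of products
$\nabla^{l+1}p\,\delta^{j_1}n\cdots\delta^{j_r}n$, with coefficients polynomial
in $n$, in which $l+\sum j_i=k-1$ and $l,j_i\leq k-2$. Every factor lies in
$H^1(\Gamma)$, with $|\nabla^{l+1}p|_1\leq C\Hc_{l+2}$ and
$|\delta^jn|_1\leq C\Nc_{j+2}$. When $k\geq4$, at most one of
$l,j_1,\dots,j_r$ equals $k-2$. So \eqref{bprod} gives, for all $k\geq3$,
\[
|e_2|_{1/2}\leq C(\Hc_k+\Hc_{k_-}\Nc_k).
\]

From \eqref{ids} we get
\[
\pa_tn_i=-n_l\delta_iv^l,\qquad
[\pa_t,\delta_i]=(n_in_l\delta_jv^l-\delta_iv^j)\delta_j.
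\]
Therefore $\pa_t(\gamma^{-1}\delta^{k-1}n)=-N_l\Pi^k\nabla^kv^l+e_1$, where
$e_1$ consists of terms $\Phi\,\delta^{k-1}n$ and of monomials covered by
Lemma \ref{mon}(iii). Thus $|e_1|_0\leq C\Nc_k$. By \eqref{redk}, the stated
equations hold with
\begin{align*}
\tilde g_1&=[\Pi^k,\Lambda]\phi-(\pa_t\Pi^k)\chi+\Pi^kg_1-e_1,\\
\tilde g_2&=(\pa_t\Pi^k)\phi-\gamma a\Pi^k\chi+\Pi^kg_2-e_2.
\end{align*}
Since $|\Pi|_{3/2}+|\pa_t\Pi|_{3/2}\leq C$, the estimate follows from
\eqref{redk} and \eqref{comm}.
\end{proof}

\subsection{Energy estimates}
We define
\[
\Ec_k=\|\pa\pa_t^{k-1}p\|_0+\tn\omega_{k-1}+|\tilde\psi|_0+|\tilde\phi|_{1/2}.
\]

\begin{lem}\label{coerc}
At each time, $\Nc_k\leq C_0(\Ec_k+\Lc_k)$ and $\Ec_k\leq C\Nc_k$, with
constants that depend only on the norms at that time.
\end{lem}

\begin{proof}
The second bound follows from Lemma \ref{mon} and \eqref{redk}. For the first,
call a quantity \emph{controlled} if it is at most $C_0(\Ec_k+\Lc_k)$.

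Apply $D^\alpha\pa_t^j$, with $|\alpha|+j=k-2$, to \eqref{wave}. The commutators
are lower order. By \eqref{ellD} and \eqref{force},
\[
\|\pa_t^jp\|_{k-j}\leq C_0\bigl(\|\pa_t^{j+1}p\|_{k-j-1}
+\|\pa_t^{j+2}p\|_{k-j-2}+\Lc_k\bigr).
\]
By downward induction on $j$, the norm $\tn p_k$ is controlled. Next apply
$\pa^\alpha$, with $|\alpha|=k-1$, to \eqref{P} and to the definition of
$\omega$. The commutators are again lower order, so the $L^2$ norms of
\[
\pa^\alpha\pa_tv,\qquad\nabla\cdot\pa^\alpha v,\qquad
H_{jl}\nabla_i\pa^\alpha v^l-H_{il}\nabla_j\pa^\alpha v^l
\]
are controlled.

It remains to find a boundary condition for $v$. For
$\mathbf i=(\mathbf i',j)$ put $\zeta_{\mathbf i}=(M\nabla_{\mathbf i'}W)_j$.
Modulo lower order terms,
\[
(M\nabla_{\mathbf i}W)_l-\nabla_l\zeta_{\mathbf i}\equiv\nabla_{\mathbf i'}\omega_{jl}.
\]
By \eqref{piola} and \eqref{pot}, the norm $|\phi-\zeta|_{1/2}$ is controlled.
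Hence so is $|\Pi^k\zeta|_{1/2}$. Since $p|_\Gamma=0$, on $\Gamma$ we have
\[
HZ_1\cdots Z_{k-1}v=(MZ_1\cdots Z_{k-1}W)'
=\zeta(Z_1\eta,\dots,Z_{k-1}\eta,\cdot)+Q,
\]
where $Q$ and $DQ$ are lower order. The vectors $Z\eta$ are fixed by $\Pi$ and
are bounded by $C_0$ in $H^{3/2}(\Gamma)$. So
$|\Pi HZ_1\cdots Z_{k-1}v|_{1/2}$ is controlled, and \eqref{ellC} shows that
$\tn W_k$ is controlled. Finally, \eqref{redk} controls $|\chi|_0$, and with it
the norm of $\delta^{k-1}n=-\gamma(\tilde\psi+\Pi^k\chi)$. The norms
$|\delta^jn|_0$ with $j\leq k-2$ are controlled by the trace theorem and
Lemma \ref{mon}(ii).
\end{proof}

\begin{prop}\label{energy}
\emph{(i)} Given $R$ and $c_*$, there are $\epsilon_1,R_1>0$ with the following
property. Suppose that $\Uc$ is smooth and admissible on $[0,T]$ and
$2c_*$-nondegenerate at $t=0$, and that
\[
\Nc_3(0)\leq R,\qquad T+\int_0^T\tn f_3\,dt\leq\epsilon_1.
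\]
Then $\Uc$ is $c_*$-nondegenerate and $\Nc_3\leq R_1$ on $[0,T]$.

\emph{(ii)} For $k\geq4$,
\[
\sup_{[0,T]}\Nc_k\leq C_k\Bigl(\Nc_k(0)+\int_0^T\tn f_k\,dt\Bigr),
\]
where $C_k$ depends on $c_*$, $\sup\Nc_{k-1}$ and $\int_0^T\tn f_{k-1}\,dt$.
\end{prop}

\begin{proof}
The function $w=\pa_t^{k-1}p$ vanishes on $\Gamma$. Because $\pa_tD\eta=Dv$,
the commutator $[\Box,\pa_t^{k-1}]p$ consists of monomials of weight at most
$k-1$. So $\|\Box w\|_0\leq C\Rc_k$. Multiplying by $J\pa_tw$ and integrating
by parts gives
\[
\frac d{dt}\int_\Omega\bigl((\mu-H^{ij}m_im_j)(\pa_tw)^2
+H^{ij}\nabla_iw\nabla_jw\bigr)J\,dy\leq C\Rc_k\|\pa w\|_0.
\]
By \eqref{vort}, $\tn{\pa_t\omega}_{k-1}\leq C\Rc_k$. We estimate
$(\tilde\psi,\tilde\phi)$ by Lemma \ref{surf}, using \eqref{kappa}. By
Proposition \ref{hidden} and the Cauchy--Schwarz inequality, the sources in
Lemma \ref{sys} have time integral at most $C(\varepsilon_I\Nc_I+b_I)$.
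Finally, interpolation between $L^2$ and $H^1$ gives
\[
\|\pa^\alpha W(t)-\pa^\alpha W(t_0)\|_{3/4}\lesssim|I|^{1/4}\Nc_I,\qquad|\alpha|<k,
\]
so that $\Lc_k(t)-\Lc_k(t_0)\lesssim\varepsilon_I\Nc_I+b_I$ on $I$. Together
with Lemma \ref{coerc}, these estimates yield
\begin{equation}\label{master}
\Nc_I\leq C_0e^{C\varepsilon_I}
\bigl((\Ec_k+\Lc_k)(t_0)+C\varepsilon_I\Nc_I+Cb_I\bigr).
\end{equation}

For (i), let $R_0\geq1$ be a bound for $(\Ec_3+\Lc_3)(0)$ in terms of $R$ and
$c_*$. Take the constant $C_0$ that corresponds to $\Lc_3\leq R_0+1$, and put
$R_1=2R+4C_0R_0$. Suppose that $\Nc_3\leq R_1$ on $I=[0,t_1]$. If $\epsilon_1$
is small in terms of $R_1$ and $c_*$, the above H\"older estimate shows that
$\Uc$ is $c_*$-nondegenerate and that $\Lc_3\leq R_0+1$ on $I$. As
$b_I\leq\varepsilon_I$, the estimate \eqref{master} then gives
$\Nc_I\leq R_1/2$. A continuity argument completes the proof of (i).

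For (ii), we divide $[0,T]$ into a bounded number of intervals on which
$\varepsilon_I$ is small enough for $\Nc_I$ to be absorbed in \eqref{master}.
\end{proof}

\subsection{The linearized estimate}

\begin{prop}\label{linest}
Every variation satisfies
\[
\sup_{[0,T]}\bigl(\|\dot\Uc\|_0+|n\cdot X|_0\bigr)\leq
C\Bigl(\|\dot\Uc(0)\|_0+|X(0)|_0+\int_0^T\|\Pc'(\Uc)\dot\Uc\|_0\,dt\Bigr),
\]
where $C$ depends only on $c_*$, $\sup\Nc_3$ and $\int_0^T\tn f_3\,dt$.
\end{prop}

\begin{proof}
Let $U$ and $\psi$ be as in \eqref{piola}--\eqref{linbc}, and put
\[
\Yc=\|(U,X,\dot S)\|_0+|\psi|_0,\qquad
\Rc=\|\Pc'(\Uc)\dot\Uc\|_0+(1+\tn f_3)\Yc.
\]
Then $\Yc$ is equivalent to the norm to be estimated, and
$\|\pa_t(\Mt U)+L(D)U\|_0\leq C\Rc$. Let $\phi$ and $\chi$ be given by
Lemma \ref{red}. By \eqref{linbc}, the pair $(\psi-\chi,\phi)$ solves
\eqref{ww} with sources bounded by $C\Rc$. Define
\[
E=\int_\Omega U\cdot\Mt U\,dy+\ip{\gamma a\psi}\psi,\qquad
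E_\Gamma=\ip{\gamma a(\psi-\chi)}{\psi-\chi}+\ip{\Lambda\phi}\phi.
\]
Lemma \ref{surf} and \eqref{kappa}, with $k=3$, give
$E_\Gamma(t)^{1/2}\leq C(\Yc(0)+\int_0^t\Rc)$. On the other hand, direct
differentiation gives
\[
\frac{dE}{dt}=\int_\Gamma\gamma\,\pa_ta\,\psi^2+O(\Yc\Rc),\qquad
\frac{dE_\Gamma}{dt}=\int_\Gamma\gamma\,\pa_ta\,(\psi-\chi)^2+O(\Yc\Rc).
\]
The two integrals differ by at most
$C|\pa_ta|_{L^4}|\chi|_{L^4}|2\psi-\chi|_0\leq C\Yc^2$. Hence
$|\frac d{dt}(E-E_\Gamma)|\leq C\Yc\Rc$. Since also $\|\pa_tX\|_0\leq C\Yc$, we
obtain $\sup_{[0,t]}\Yc\leq C(\Yc(0)+\int_0^t\Rc)$. Gronwall's inequality
finishes the proof.
\end{proof}

\begin{rem}\label{smuniq}
Two smooth admissible solutions of \eqref{P} with the same data and the same
$f$ coincide. Indeed, their difference $\dot\Uc$ satisfies
$|\Pc'(\Uc)\dot\Uc|\lesssim|\dot\Uc|+|D\dot\Uc|^2$, and
$\|D\dot\Uc\|_{L^4(\Omega)}^2\lesssim\|\dot\Uc\|_{C^2}\|\dot\Uc\|_0$. So
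Proposition \ref{linest} and Gronwall's inequality give $\dot\Uc=0$.
\end{rem}

\section{The regularized problem}\label{reg}

\subsection{Initial data}
From now on $s\geq3$ is real and $k=\lfloor s\rfloor$. Consider nondegenerate
data
\[
(\eta_0,S,W_0)\in H^{s+1/2}(\Omega)\times H^s(\Omega)\times H^s(\Omega).
\]
Differentiating $\pa_t\eta=v$ and $\pa_tW=M^{-1}(F-L(\nabla)W)$ formally, we
obtain the time derivatives $W_j=(p_j,v_j)$ of $W$ at $t=0$, for $j\leq k$. By
\eqref{mult}, $W_j\in H^{s-j}(\Omega)$, and $W_j$ depends continuously on the
data.

\begin{Def}\label{data}
We call $(\eta_0,S,W_0)$ \emph{compatible $H^s$ data} if $p_j|_\Gamma=0$ for
$0\leq j<s-1/2$. When $s=k+1/2$, we also require that the extension of $p_k$ by
zero lie in $H^{1/2}(\R^3)$, and we include this norm in the topology of the
data.
\end{Def}

For $s=3$ these are the three conditions $p_0=p_1=p_2=0$ on $\Gamma$, which
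every $H^3$ solution has to satisfy.

\subsection{Smoothing}
Extend $\eta_0$, $S$ and the $W_j$ to $\R^3$ with a fixed Sobolev extension
operator. When $s=k+1/2$, extend $p_k$ by zero instead. Let $c_i$, $i\geq0$, be
the sum of the norms of the $i$th Littlewood--Paley blocks of these extensions,
taken in $H^{s+1/2}$, $H^s$ and $H^{s-j}$ respectively. Fix $\epsilon>0$
smaller than the distance from $s$ to $\frac12\mathbb Z\setminus\{s\}$, and put
\[
c(\lambda)=\lambda^{-\epsilon}
+\sum_{i\geq0}\min\{2^i/\lambda,\lambda/2^i\}^\epsilon c_i,\qquad\lambda\geq1.
\]
Then $\sum_ic(2^i)^2<\infty$ and, for $r>\epsilon$,
\begin{equation}\label{slow}
\int_1^\lambda\tau^rc(\tau)\frac{d\tau}\tau\lesssim\lambda^rc(\lambda),\qquad
\int_\lambda^\infty\tau^{-r}c(\tau)\frac{d\tau}\tau\lesssim\lambda^{-r}c(\lambda).
\end{equation}
In the rest of this section $\lambda$ is large and $c=c(\lambda)$. The
threshold for $\lambda$ and all implicit constants are uniform on compact sets
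of compatible data.

\begin{lem}\label{approx}
There are maps $\Uc_a^\lambda$, polynomial in $t$, and functions $f^\lambda$,
all smooth in $(\lambda,t,y)$, with the following properties. For all $t$, the
map $\Uc_a^\lambda$ satisfies $\pa_t\eta=v$, $\pa_tS=0$ and $p|_\Gamma=0$. It
is admissible for $0\leq t\leq3/\lambda$, and
$f^\lambda=\theta(\lambda t)\Pc(\Uc_a^\lambda)$. At $t=0$ we have
$(\eta_a^\lambda,S_a^\lambda,\pa_t^jW_a^\lambda)\to(\eta_0,S,W_j)$ in
$H^{s+1/2}\times H^s\times H^{s-j}$ for $j\leq k$, and
\begin{equation}\label{ap1}
\Nc_k\lesssim1,\qquad\Nc_{k+1}\lesssim\lambda^{k+1-s}c,\qquad
\|\pa_\lambda\Uc_a^\lambda\|_0+|\pa_\lambda\eta_a^\lambda|_0\lesssim\lambda^{-1-s}c.
\end{equation}
Furthermore, for $0\leq j\leq k+1$,
\begin{equation}\label{ap2}
\int_0^\infty\tn{f^\lambda}_j\,dt\lesssim\lambda^{j-s}c,\qquad
\int_0^\infty\|\pa_\lambda f^\lambda\|_0\,dt\lesssim\lambda^{-1-s}c.
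\end{equation}
\end{lem}

\begin{proof}
\underline{Smoothing of the data:}
Let $\Jc_\lambda w$ be the result of applying the Fourier multiplier
$\theta(|D|/\lambda)$ to the extension of $w$. If $w$ is one of the above
functions and $r$ is its Sobolev index, then frequency localization gives
\begin{equation}\label{block}
\|\lambda\pa_\lambda\Jc_\lambda w\|_i\lesssim\lambda^{i-r}c\quad(i\geq-1),\qquad
|\lambda\pa_\lambda\Jc_\lambda w|_i\lesssim\lambda^{i+1/2-r}c\quad(i\geq0).
\end{equation}
We smooth $\eta_0$, $S$ and $v_j$ with $\Jc_\lambda$. For the pressure we set
\[
p_j^\lambda=\Jc_\lambda p_j-q^\lambda,\qquad
q^\lambda=\theta(\lambda d)\,(\Jc_\lambda p_j)\circ\pi,
\]
where $d$ is the distance to $\Gamma$ and $\pi$ is the nearest point
projection. Thus $p_j^\lambda|_\Gamma=0$.

With $r=s-j$, we claim that $|\Jc_\lambda p_j|_i\lesssim\lambda^{i+1/2-r}c$ for
integers $i\geq0$. If $i+1/2>r$, we integrate \eqref{block} from $1$ to
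$\lambda$ and use \eqref{slow}. If $i+1/2<r$, we integrate from $\lambda$ to
$\infty$ and use $p_j|_\Gamma=0$. In the remaining case $s=k+1/2$. Here $p_j$
has zero trace if $j<k$, and the claim at $i=r-1/2$ follows by interpolation
between $i-1$ and $i+1$. If $j=k$, then $i=0$ and the extension of $p_k$
vanishes outside $\Omega$. The trace inequality for the exterior domain then
gives
\[
|\Jc_\lambda p_k|_0^2\lesssim\|\Jc_\lambda p_k-p_k\|_{L^2(\R^3)}
\|\Jc_\lambda p_k\|_{H^1(\R^3)}\lesssim c^2.
\]
This proves the claim. It implies that
$\|q^\lambda\|_i+\|\lambda\pa_\lambda q^\lambda\|_i\lesssim\lambda^{i-r}c$ for
$i\geq0$. By Poincar\'e's inequality in the strip $d\leq2/\lambda$, the same
holds for $i=-1$. In summary, $W_j^\lambda\to W_j$ in $H^{s-j}$ and, for
integers $i$,
\begin{equation}\label{Wj}
\|\lambda\pa_\lambda W_j^\lambda\|_i\lesssim\lambda^{i+j-s}c\quad(i\geq-1),\qquad
\|W_j^\lambda\|_i\lesssim\lambda^{i+j-s}c\quad(i+j>s).
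\end{equation}
The functions $\Jc_\lambda\eta_0$ and $\Jc_\lambda S$ obey the same bounds with
$j=0$.

\smallskip\noindent\underline{The approximate solution:}
Define
\[
W_a^\lambda=\sum_{j=0}^k\frac{t^j}{j!}W_j^\lambda,\qquad S_a^\lambda=\Jc_\lambda S,
\qquad\eta_a^\lambda=\Jc_\lambda\eta_0+\int_0^tv_a^\lambda.
\]
For $0\leq t\leq3/\lambda$, the bounds \eqref{Wj} give
\begin{equation}\label{Ua}
\tn{\Uc_a^\lambda}_k\lesssim1,\quad
\tn{\Uc_a^\lambda}_j\lesssim\lambda^{j-s}c\ \ (j=k+1,k+2),\quad
\tn{\lambda\pa_\lambda\Uc_a^\lambda}_1\lesssim\lambda^{1-s}c.
\end{equation}
In particular, $\Uc_a^\lambda(t)$ is $C^1$ close to the data, so it is
admissible. By \eqref{block} and the trace theorem,
$|\Jc_\lambda\eta_0|_k\lesssim1$ and
$|\Jc_\lambda\eta_0|_{k+1}\lesssim\lambda^{k+1-s}c$. Both $n$ and the
coefficients of $\delta$ are smooth functions of the tangential derivatives of
$\eta|_\Gamma$. So \eqref{ap1} follows from Moser's estimates on $\Gamma$,
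\eqref{block} and \eqref{Wj}.

\smallskip\noindent\underline{The residual:}
Let $\varrho=\Pc(\Uc_a^\lambda)$, which is a function of type $\Phi$. We
differentiate it once and twice, and use \eqref{Ua} and the algebra property of
$\tn\cdot_{k-1}$. This gives
\begin{equation}\label{top}
\tn\varrho_j\lesssim\lambda^{j+1-s}c\quad(j=k,k+1),\qquad
\|\lambda\pa_\lambda\varrho\|_0\lesssim\lambda^{1-s}c.
\end{equation}
For $l\leq k-1$, put $\varrho_l=\pa_t^l\varrho|_{t=0}$. By the definition of
the $W_j$, we have $\varrho_l\to0$ in $L^2$ as $\lambda\to\infty$. With
$w=\lambda\pa_\lambda\Uc_a^\lambda$, the function $\lambda\pa_\lambda\varrho_l$
is a sum of products $\pa_t^i\Phi\cdot\pa_t^{l-i}(w,\pa w)$ at $t=0$. The first
factor is bounded in $H^{k-1-i}$. By \eqref{Wj}, the second has norm
$\lesssim\lambda^{l-s}c$ in $H^{i-1}$. Multiplication maps these two spaces
into $H^{-1}$: for $i=0$ because $H^2\cdot H^1_0\subset H^1_0$, and for
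$i\geq1$ because $L^2\cdot L^6\subset H^{-1}$. Integrating from $\lambda$ to
$\infty$, we obtain $\|\varrho_l\|_{-1}\lesssim\lambda^{l-s}c$.

Interpolation with the bound on $\|\varrho_l\|_{k-l}$ from \eqref{top} gives
$\|\varrho_l\|_0\lesssim\lambda^{l+1-s}c$. By Taylor's formula and \eqref{top},
it follows that $\|\pa_t^l\varrho\|_0\lesssim\lambda^{l+1-s}c$ for $l\leq k$
and $t\leq3/\lambda$. Interpolating once more in $y$, we see that the first
bound in \eqref{top} holds for all $0\leq j\leq k+1$. As $f^\lambda$ vanishes
for $t\geq2/\lambda$, this proves \eqref{ap2}.
\end{proof}

\subsection{Smooth solutions}
Given $T>0$, let $\Fs$ be the space of smooth vector valued functions on
$[0,T]\times\overline\Omega$ that vanish to infinite order at $t=0$. Let
$\Fs_D$ consist of those $\R^4$-valued $w\in\Fs$ with $w_0|_\Gamma=0$. Each
$w\in\Fs_D$ defines a variation $\iota w=(\int_0^tw',0,w)$.

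\begin{lem}\label{NM}
Let $\Uc_*^\lambda$ be a smooth family of smooth admissible maps on $[0,T]$,
defined for $\lambda$ near $\lambda_1$. For $(\lambda,r)$ near $(\lambda_1,0)$
in $\R\times\Fs$, there is $w\in\Fs_D$, depending smoothly on $(\lambda,r)$,
such that $\Uc_*^\lambda+\iota w$ is admissible and
$\Pc(\Uc_*^\lambda+\iota w)=\Pc(\Uc_*^\lambda)+r$.
\end{lem}

\begin{proof}
We use the Nash--Moser theorem in the following form
\cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. Suppose that a smooth tame map,
defined on an open subset of a tame Fr\'echet space and with values in another,
has an everywhere invertible derivative, and that the family of inverses is
continuous and tame. Then the map has smooth local inverses.

By Seeley extension, $\Fs$ and $\Fs_D$ are tame direct summands of spaces of
smooth functions on a torus, so they are tame. The map
\[
(\lambda,w)\longmapsto\bigl(\lambda,\Pc(\Uc_*^\lambda+\iota w)-\Pc(\Uc_*^\lambda)\bigr)
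\]
is built from $\iota$ and a nonlinear differential operator, so it is smooth
and tame near $(\lambda_1,0)$. Its derivative is triangular, and we need only
solve $\Pc'(\Uc)\iota w=r$ for admissible $\Uc$ and $r\in\Fs$.

In \eqref{piola}--\eqref{linbc}, substitute $w=\dot W=\Tt U+X\cdot\nabla W$ and
$\psi=P/(\gamma a)$, and adjoin the equation $\pa_tX=w'$. The result is a
system of the form \eqref{lsys} for $(U,X)$. Conversely, if $(U,X)\in\Fs$
solves that system, then $N\cdot X$ and $P/(\gamma a)$ solve the same ordinary
differential equation on $\Gamma$. They therefore agree, which means that
$w\in\Fs_D$. Proposition \ref{smooth} and the Sobolev embedding now show that
the inverses exist and are tame. Their continuity follows from the tame
estimate and the identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$.
\end{proof}

\begin{prop}\label{family}
Suppose that the data are $4c_*$-nondegenerate and that
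$\|\eta_0\|_{7/2}+\|(S,W_0)\|_3\leq R$. There is $T=T(R,c_*)>0$ such that, for
large $\lambda$, the equation $\Pc(\Uc)=f^\lambda$ has a smooth, admissible,
$c_*$-nondegenerate solution $\Uc^\lambda$ on $[0,T]$ with initial value
$\Uc_a^\lambda(0)$. It is smooth in $\lambda$ and, uniformly on $[0,T]$,
\begin{equation}\label{env}
\Nc_k\lesssim1,\qquad\Nc_{k+1}\lesssim\lambda^{k+1-s}c,\qquad
\|\pa_\lambda\Uc^\lambda\|_0+|n\cdot\pa_\lambda\eta^\lambda|_0\lesssim\lambda^{-1-s}c.
\end{equation}
\end{prop}

\begin{proof}
For large $\lambda$, the map $\Uc_a^\lambda$ is $2c_*$-nondegenerate at $t=0$,
and $\Nc_3(0)$ is bounded in terms of $R$ and $c_*$. Let $\epsilon_1$ be the
corresponding number from Proposition \ref{energy}(i), and put
$T=\epsilon_1/2$. By \eqref{ap2}, we may assume that
$\int\tn{f^\lambda}_3\leq\epsilon_1/2$.

The map $\Uc_a^\lambda$ is a solution on $[0,1/\lambda]$. By Remark
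\ref{smuniq}, it has a maximal smooth admissible continuation within $[0,T]$,
to an interval with right endpoint $T_1$. Proposition \ref{energy} bounds all
of its derivatives and keeps it $c_*$-nondegenerate. So it is smooth and
admissible on $[0,T_1]$.

Suppose that $T_1<T$. Extend the solution to a smooth admissible map $\Uc_*$ on
a slightly longer interval. Since $f^\lambda-\Pc(\Uc_*)$ vanishes for
$t\leq T_1$, we have
\[
r_\sigma=\theta\bigl((t-T_1)/\sigma\bigr)\bigl(f^\lambda-\Pc(\Uc_*)\bigr)
\longrightarrow0\quad\text{in $\Fs$ as }\sigma\to0.
\]
Lemma \ref{NM} then gives a solution on $[0,T_1+\sigma]$, which is a
contradiction. Hence $T_1=T$.

To prove smoothness at $\lambda=\lambda_1$, we apply Lemma \ref{NM} with
$\Uc_*^\lambda=\Uc^{\lambda_1}+\Uc_a^\lambda-\Uc_a^{\lambda_1}$ and
$r=f^\lambda-\Pc(\Uc_*^\lambda)$, which vanishes near $t=0$, and we use Remark
\ref{smuniq}. The first two bounds in \eqref{env} follow from Lemma
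\ref{approx} and repeated use of Proposition \ref{energy}(ii). The third is
Proposition \ref{linest} for $\dot\Uc=\pa_\lambda\Uc^\lambda$.
\end{proof}

\section{Local-in-time well-posedness for the relativistic Euler equations}\label{lwp}

We say that the boundary of a solution is \emph{of class $C_tH^s$} if the
following holds near each point of $\Sigma$. After a rotation of the $x$-axes,
and in a box with square base $B\subset\R^2$, the fluid occupies the region
$x^3<\xi(t,x^1,x^2)$, where $\xi$ is continuous in $t$ with values in $H^s(B)$.

\begin{thm}\label{main}
Let $s\geq3$. Suppose that $(\eta_0,S,W_0)$ are compatible $H^s$ data that are
$4c_*$-nondegenerate and satisfy $\|\eta_0\|_{7/2}+\|(S,W_0)\|_3\leq R$. Then
there is $T=T(R,c_*)>0$, independent of $s$, for which the following hold.
\begin{enumerate}
\item[(i)] The equation $\Pc(\Uc)=0$ has an admissible solution on $[0,T]$ with
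these data. It satisfies
\[
\pa_t^j\Uc\in C\bigl([0,T],H^{s-j}(\Omega)\bigr),\qquad0\leq j\leq s,
\]
its boundary is of class $C_tH^s$, and $a\geq c_*$. It therefore determines a
solution of \eqref{eul}--\eqref{bc} that obeys the Taylor sign condition.
\item[(ii)] The solution is unique among admissible solutions that have the
regularity stated in \emph{(i)} with $s=3$.
\item[(iii)] If a sequence of such data converges to $(\eta_0,S,W_0)$ in the
topology of Definition \ref{data}, then the solutions converge in the spaces in
\emph{(i)}, and their boundary graphs converge in $C_tH^s$.
\end{enumerate}
\end{thm}

\begin{proof}
\underline{Existence:}
Let $\Uc^\lambda$ be the family from Proposition \ref{family}, and put
$d_i=\Uc^{2^{i+1}}-\Uc^{2^i}$. By \eqref{env},
\begin{equation}\label{dy}
\|d_i\|_0\lesssim2^{-is}c(2^i),\qquad\|d_i\|_{k+1}\lesssim2^{i(k+1-s)}c(2^i).
\end{equation}
By \eqref{sum}, the sequence $\Uc^{2^i}$ converges in $C([0,T],H^s(\Omega))$ to
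a limit $\Uc$, and
\begin{equation}\label{tail}
\sup_{[0,T]}\|\Uc-\Uc^{2^j}\|_s^2\lesssim\sum_{i\geq j}c(2^i)^2.
\end{equation}
The limit is $c_*$-nondegenerate and takes the given data. It solves
$\Pc(\Uc)=0$, by \eqref{ap2}. The regularity of its time derivatives follows
from the equation and \eqref{mult}, in the same way as that of the $W_j$.

Fix a point of $\Sigma$, and a box and a time interval in which the boundary is
a $C^1$ graph with $n_3$ bounded below. By \eqref{env} and interpolation,
$\eta^\lambda\to\eta$ in $C^1$. So for large $\lambda$, the boundary of
$\Uc^\lambda$ is a graph $\xi^\lambda$ in the same box. On this graph, for
$i=1,2$,
\[
\pa_\lambda\xi^\lambda=\frac{n\cdot\pa_\lambda\eta^\lambda}{n_3},\qquad
\frac{\pa\xi^\lambda}{\pa x^i}=-\frac{n_i}{n_3},
\]
and differentiation with respect to the graph coordinate $x^i$ is given by
$\delta_i-(n_i/n_3)\delta_3$. Lemma \ref{mon}(iii), at level $k+1$, shows that
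$\|\xi^\lambda\|_{H^{k+1}(B)}\lesssim\Nc_{k+1}$. Hence \eqref{dy} and
\eqref{tail} also hold for $\xi^\lambda$. This proves (i).

For later use, note that $\pa_tp=\nabla_0p+v\cdot\nabla p$ implies
$|\nabla\pa_tp|_1\leq C(1+\Hc_3)$ for the smooth solutions. For each $t>0$, the
equation shows that $\pa_tp^{2^i}\to\pa_tp$ in $H^2(\Omega)$. By Proposition
\ref{hidden} and Fatou's lemma, the limit satisfies
\begin{equation}\label{kone}
\kappa_1:=1+|\nabla\pa_tp|_1\in L^2(0,T).
\end{equation}

\smallskip\noindent\underline{Uniqueness:}
We label the solution just constructed by $1$, and a second solution by $2$.
It suffices to show that if they agree at a time $t_0$, then they agree shortly
afterwards. We extend the first solution beyond $\Omega$ with a linear Sobolev
extension operator in $y$, and then pass to Eulerian coordinates. For $t$ near
$t_0$, its fields $(W_1,S_1)$ are defined and $C^1$ on a fixed neighbourhood of
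both fluid domains $\Omega^1$ and $\Omega^2$, and $S_1$ is transported by
$v_1$. The material derivative $Q$ of $p_1$ is bounded in $H^2$, and so is the
residual $\varrho$ of $W_1$ in \eqref{sym}. By the Taylor sign condition, $p_1$
is comparable to the signed distance to $\pa\Omega^1$ near that surface. As
$\varrho$ lies in $C^{1/2}$ and vanishes on $\Omega^1$, we have
$\varrho^2\lesssim|p_1|$ on $\Omega^2\setminus\Omega^1$.

Put $w=W_2-W_1$, let $M_2$ be $M$ evaluated on the second solution, and define
\[
\mathcal D=\frac12\int_{\Omega^2}\bigl(w\cdot M_2w+(S_2-S_1)^2\bigr)dx
+\int_{\Omega^1}p_1\,dx-\int_{\Omega^2}p_1\,dx.
\]
The last two terms add up to the integral of $|p_1|$ over the symmetric
difference $\Delta$ of the two domains. We subtract the equations and use
$p_2|_{\pa\Omega^2}=0$. The derivative of the first term is then
\[
\int_{\pa\Omega^2}p_1(v_2-v_1)\cdot n+O(\mathcal D),
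\]
where $n$ is the outward normal of $\Omega^2$. By the transport theorem, the
derivative of the other two terms is
\[
\Bigl(\int_{\Omega^1}-\int_{\Omega^2}\Bigr)(Q+p_1\nabla\cdot v_1)
-\int_{\pa\Omega^2}p_1(v_2-v_1)\cdot n.
\]
The boundary integrals cancel, so $\mathcal D'\lesssim\mathcal D+\int_\Delta|Q|$.

Cover $\Delta$ by finitely many boxes in which both boundaries are graphs. In
one of them let $z=\xi_2-\xi_1$, so that $\|z\|_{L^2(B)}^2\lesssim\mathcal D$.
Since $Q$ vanishes on $\pa\Omega^1$, Taylor's formula in $x^3$ gives
\[
|Q(x^1,x^2,\xi_1+\sigma)|\leq|\sigma|Q_1+|\sigma|^{3/2}Q_2.
\]
Here $Q_1$ is the trace of $|\nabla_3Q|$ on $\pa\Omega^1$, and $Q_2$ is the
$L^2$ norm of $\nabla_3^2Q$ in $x^3$. Thus $\|Q_1\|_{H^1(B)}\lesssim\kappa_1$
and $\|Q_2\|_{L^2(B)}\lesssim1$. As $z$ is bounded in $H^3(B)$, interpolation
gives $\|z\|_{L^\infty}^{3/2}\lesssim\|z\|_{L^2}$. By H\"older's inequality and
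the last bound in \eqref{bprod},
\[
\int_B\bigl(z^2Q_1+|z|^{5/2}Q_2\bigr)
\lesssim\sqrt q\,\kappa_1\mathcal D^{1-1/q}+\mathcal D,
\]
uniformly for $q\geq2$. So $\mathcal D'\leq C\sqrt q\,\kappa_1\mathcal D^{1-1/q}$.
Since $\mathcal D(t_0)=0$, it follows that
$\mathcal D(t)\leq(Cq^{-1/2}\int_0^T\kappa_1)^q$. Letting $q\to\infty$ and
using \eqref{kone}, we get $\mathcal D=0$. The domains and the Eulerian fields
therefore agree. So do the flow maps, because the velocity is Lipschitz.

\smallskip\noindent\underline{Continuous dependence:}
A convergent sequence of data, together with its limit, is a compact set. The
right hand side of \eqref{tail} therefore tends to zero as $j\to\infty$,
uniformly along the sequence. For fixed $\lambda$, the maps $\Uc_a^\lambda$ and
the forcing terms $f^\lambda$ converge in $C^\infty$ along the sequence. By
Proposition \ref{energy}, the solutions $\Uc^\lambda$ are bounded in
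$C^\infty$. By the Arzel\`a--Ascoli theorem and Remark \ref{smuniq}, they
converge in $C^\infty$ to the regularized solution for the limiting data.
Together with \eqref{tail} and its analogue for the graphs, this gives
convergence in $C_tH^s$. The time derivatives converge by the equation.
\end{proof}

\begin{rem}
(i) The assumption $\eta_0\in H^{s+1/2}$ concerns only the choice of labels.
Given a bounded domain with $H^s$ boundary, write the boundary as a small graph
over a smooth surface $\Gamma$ along a smooth transversal vector field.
Extending the height function into $\Omega$, with the usual gain of half a
derivative, produces such an $\eta_0$. Also, composition with an $H^s$
diffeomorphism preserves $H^s$ when $s>5/2$. In Eulerian terms, both the
hypothesis and the conclusion of Theorem \ref{main} are thus that $(p,u,S)$ and
the boundary are of class $H^s$.

(ii) The theorem holds for every system of the form \eqref{sym}. This includes
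the non-relativistic Euler equations with variable entropy and a smooth
external force, for which
$M=\operatorname{diag}((\rho c_s^2)^{-1},\rho,\rho,\rho)$.
\end{rem}

\appendix

\section{Calculus inequalities and elliptic estimates}

\subsection{Calculus inequalities}
We use the Sobolev, trace, interpolation and Moser inequalities freely; see
\cite{Tay} and \cite[Appendix C]{Ol}. In dimension $d$,
\begin{equation}\label{mult}
H^{r_1}\cdot H^{r_2}\subset H^{r}\quad\text{if }r_1,r_2\geq r\geq0
\text{ and }r_1+r_2-r>d/2.
\end{equation}
Together with the Leibniz rule, this gives
\begin{equation}\label{alg}
\begin{aligned}
\tn{uw}_j&\lesssim\tn u_{\max\{j,2\}}\tn w_j&&(j\geq0),\\
\tn{uw}_j&\lesssim\tn u_j\tn w_{j-1}+\tn u_{j-1}\tn w_j&&(j\geq3).
\end{aligned}
\end{equation}
On the surface $\Gamma$, and likewise on a square,
\begin{equation}\label{bprod}
\begin{gathered}
|bu|_{1/2}\lesssim|b|_{L^\infty}|u|_{1/2}+|b|_{3/2}|u|_0,\\
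|u_1\cdots u_r|_{1/2}\lesssim|u_1|_1\cdots|u_r|_1,\qquad
|u|_{L^q}\lesssim\sqrt q\,|u|_1\quad(2\leq q<\infty).
\end{gathered}
\end{equation}
The first of these follows from Bony's decomposition: in the paraproduct in
which $u$ has the lower frequency, the part of $u$ below frequency $2^j$ is
$O(2^j|u|_0)$ pointwise. The second follows from \eqref{mult}, and the third is
the critical Sobolev inequality. Finally, if $0<s<k+1$, then real interpolation
gives, on any bounded Lipschitz domain,
\begin{equation}\label{sum}
\Bigl\|\sum_id_i\Bigr\|_{H^s}^2\lesssim
\sum_i\bigl(2^{2is}\|d_i\|_{L^2}^2+2^{2i(s-k-1)}\|d_i\|_{H^{k+1}}^2\bigr).
\end{equation}

\subsection{Elliptic estimates}

\begin{lem}
Let $A$ and $H$ be matrix fields bounded in $H^2(\Omega)$, with $A$ uniformly
invertible and $H$ symmetric and uniformly positive. Define $\nabla$ and $\Pi$
from $A$ as in Section \ref{form}. If $j\geq2$ and $u|_\Gamma=0$, then
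\begin{equation}\label{ellD}
\|u\|_j\lesssim\sum_{|\alpha|=j-2}\|H^{il}A^a_iA^b_l\pa_a\pa_bD^\alpha u\|_0
+\|u\|_{j-1}.
\end{equation}
For a vector field $v$ and $k\geq3$,
\begin{multline}\label{ellC}
\|v\|_k\lesssim\sum_{|\alpha|=k-1}\Bigl(\|\nabla\cdot D^\alpha v\|_0
+\sum_{i,j}\|H_{jl}\nabla_iD^\alpha v^l-H_{il}\nabla_jD^\alpha v^l\|_0\Bigr)\\
+\sum|\Pi HZ_1\cdots Z_{k-1}v|_{1/2}+\|v\|_{k-1/4}.
\end{multline}
\end{lem}

\begin{proof}
If $A$ and $H$ are constant, a linear change of variables turns these into the
classical estimates for the Dirichlet Laplacian and for the div--curl system
with prescribed tangential trace \cite[Chapter 5]{Tay}. In general, $A$ and $H$
are bounded in $C^{1/2}$. We use a fine partition of unity and freeze them on
each patch. The interior errors are bounded by a small multiple of the top norm
plus a norm of one order less. For the boundary term, let $b$ be an extension
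of $\Pi H$ minus its frozen version, and let $\zeta$ be the cutoff. Then
\[
\|\zeta bZ_1\cdots Z_{k-1}v\|_1\lesssim
\sup_{\operatorname{supp}\zeta}|b|\,\|\zeta D^kv\|_0
+C_\zeta(1+\|Db\|_{L^4})\|v\|_{W^{k-1,4}}.
\]
The first term is absorbed, and $H^{k-1/4}\subset W^{k-1,4}$.
\end{proof}

\section{Linear surface waves}\label{LSW}

In this appendix, $\Mt$ is any smooth, symmetric, positive definite $4\times4$
matrix on $I\times\overline\Omega$, where $I=[t_0,t_1]$, and $a$ and $\gamma$
are smooth positive functions on $I\times\Gamma$. Constants $C_0$ depend on
positive lower bounds for $\Mt$, $a$ and $\gamma$, and on a bound for the first
line of \eqref{coef}. Constants $C$ may also depend on a bound for the second
line. A subscript $t$ denotes a time derivative.

\subsection{The Dirichlet--Neumann operator}
Let $K$ be the inverse of the lower right $3\times3$ block of $\Mt$, and put
\[
\mathfrak a(u,w)=\int_\Omega(KDu\cdot Dw+uw)\,dy,\qquad\Ac=1-\Div KD.
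\]
We write $\Ac^{-1}$ for the inverse with zero Dirichlet data. Let $\Et\phi$ be
the extension of $\phi$ with $\Ac\Et\phi=0$, and let
$\Lambda\phi=\nu\cdot KD\Et\phi$. Then $\Lambda$ is positive and self-adjoint,
and $\ip{\Lambda\phi}\phi=\mathfrak a(\Et\phi,\Et\phi)$ is equivalent to
$|\phi|_{1/2}^2$ with constants $C_0$.

Since $K\in H^2(\Omega)$, both the Dirichlet and the conormal problem for $\Ac$
have $H^2$ regularity with constants $C_0$; see \cite[Appendix D]{Ol}. It
follows that $\Lambda:H^r(\Gamma)\to H^{r-1}(\Gamma)$ is an isomorphism for
$r=1/2$ and $r=3/2$, and hence for $r=1$. It also follows that the adjoint
$\Et^*=-\nu\cdot KD\Ac^{-1}$ of $\Et$ satisfies
\begin{equation}\label{Estar}
|\Et^*\sigma|_{1/2}\leq C_0\|\sigma\|_0,\qquad|\Et^*_t\sigma|_{1/2}\leq C\|\sigma\|_0.
\end{equation}
For the second bound we use $(\Ac^{-1})_t=\Ac^{-1}\Div K_tD\Ac^{-1}$.

\begin{lem}
We have
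\begin{gather}
|\Lambda_t\phi|_{r-1}\leq C|\phi|_r\qquad(1/2\leq r\leq3/2),\label{Lt}\\
|[\Lambda,b]\phi|_0\leq C|b|_{3/2}|\phi|_{1/2}.\label{comm}
\end{gather}
\end{lem}

\begin{proof}
Since $\Et_t\phi$ vanishes on $\Gamma$, we have
$\ip{\Lambda_t\phi}\zeta=\int_\Omega K_tD\Et\phi\cdot D\Et\zeta$. This gives
\eqref{Lt} for $r=1/2$. Integration by parts gives
$\Lambda_t\phi=\nu\cdot K_tD\Et\phi-\Et^*\Div(K_tD\Et\phi)$, and hence the case
$r=3/2$. The other cases follow by interpolation.

From $\Ac(\Et b\,\Et\phi)=-2KD\Et b\cdot D\Et\phi-\Et b\,\Et\phi$ we obtain
\[
[\Lambda,b]\phi=\phi\Lambda b-\Et^*(2KD\Et b\cdot D\Et\phi+\Et b\,\Et\phi).
\]
The first term is a product of two functions in
$H^{1/2}(\Gamma)\subset L^4(\Gamma)$. The argument of $\Et^*$ lies in
$L^6\cdot L^2\subset L^{3/2}(\Omega)$. By \eqref{Estar}, $\Et$ maps
$H^{-1/2}(\Gamma)$ to $L^2(\Omega)$. By interpolation, it maps $L^2(\Gamma)$ to
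$H^{1/2}(\Omega)\subset L^3(\Omega)$. So $\Et^*$ maps $L^{3/2}(\Omega)$ to
$L^2(\Gamma)$.
\end{proof}

\subsection{Reduction to the boundary}
No boundary condition is assumed in the next lemma.

\begin{lem}\label{red}
Let $U=(P,V)$ be a smooth solution of $\pa_t(\Mt U)+L(D)U=\ft$. There are
smooth functions $\phi$ and $\chi$ on $I\times\Gamma$ such that
\begin{gather*}
V\cdot\nu=\Lambda\phi+\chi_t+g_1,\qquad\phi_t=-P+g_2,\\
|(\phi,\chi)|_{1/2}\leq C_0\|U\|_0,\qquad
|(g_1,g_2)|_{1/2}\leq C(\|U\|_0+\|\ft\|_0).
\end{gather*}
Moreover, for every $\zeta\in H^1(\Omega)$,
\begin{equation}\label{pot}
|\phi-\zeta|_{1/2}\leq C_0\bigl(\|(\Mt U)'-D\zeta\|_0+\|\zeta\|_0\bigr).
\end{equation}
\end{lem}

\begin{proof}
Write $\Mt U=(B_0,B')$. Then $V=KB'-bP$ for a vector $b$ that is a smooth
function of $\Mt$. Define $\Theta$ by
\[
\mathfrak a(\Theta,w)=\int_\Omega KB'\cdot Dw\quad\text{for all }w\in H^1(\Omega),
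\]
and put $\phi=\Theta|_\Gamma$. Taking $w=\Theta-\zeta$ gives \eqref{pot}, and
$\|\Theta\|_1\leq C_0\|U\|_0$. Since $B'_t=\ft'-DP$, the function
$R=\Theta_t+P$ satisfies
\[
\mathfrak a(R,w)=\int_\Omega\bigl((K_t(B'-D\Theta)+K\ft')\cdot Dw+Pw\bigr).
\]
So $\|R\|_1\leq C(\|U\|_0+\|\ft\|_0)$, and we take $g_2=R|_\Gamma$.

Next, $V=KB'+(\Theta b)_t-Y$, where $Y=\Theta b_t+Rb$ obeys the same $H^1$
bound as $R$. Put $\sigma=B_0+\Div(\Theta b)$. The first component of the
equation becomes
\[
\Div(KB')=\ft_0+\Div Y-\sigma_t.
\]
Taking $w$ in the range of $\Et$ in the definition of $\Theta$, we find that
$\nu\cdot KB'=\Lambda\phi+\Et^*\Div(KB')$. The formula for $V\cdot\nu$
therefore holds with
\[
\chi=\phi\,b\cdot\nu-\Et^*\sigma,\qquad
g_1=-Y\cdot\nu+\Et^*(\ft_0+\Div Y)+\Et_t^*\sigma.
\]
As $\|\sigma\|_0\leq C_0\|U\|_0$, the bounds follow from \eqref{Estar}.
\end{proof}

\subsection{The corrected energy}

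\begin{lem}\label{surf}
Let $\psi$ and $\phi$ be smooth solutions on $I\times\Gamma$ of
\begin{equation}\label{ww}
\psi_t=\Lambda\phi+g_1,\qquad\phi_t=-\gamma a\psi+g_2.
\end{equation}
Put $e=|\psi|_0+|\phi|_{1/2}$, $\mathsf g=|g_1|_0+|g_2|_{1/2}$ and
$\kappa=1+|a|_2+|a_{tt}|_0$. Then
\[
e(t)\leq C_0\exp\Bigl(C\int_{t_0}^t\kappa\Bigr)
\Bigl(e(t_0)+C\int_{t_0}^t\mathsf g\Bigr).
\]
\end{lem}

\begin{proof}
\underline{Frequency localization:}
For $\tau\geq1$ put $r=\tau^2(\Lambda+\tau^2)^{-1}$ and $Q=r(1-r)$. The
operator $Q$ selects surface waves of time frequency $\tau$. For functions that
depend on $\tau$, let $\sq u_\sigma^2=\int_1^\infty|u|_\sigma^2\,d\tau/\tau$.
The spectral theorem gives, with constants $C_0$,
\begin{equation}\label{spec}
\begin{gathered}
\sq{Q\psi}_0\simeq|\psi|_0,\qquad\sq{Q\phi}_{1/2}\simeq|\phi|_{1/2},\\
\sq{\tau^{-1}r\psi}_{1/2}+\sq{\tau^{-1}Q\psi}_{1/2}\lesssim|\psi|_0,\qquad
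\sq{\tau^{-1}r\phi}_1+\sq{\tau Q\phi}_0\lesssim|\phi|_{1/2}.
\end{gathered}
\end{equation}
It also shows that $r$ is bounded on $L^2$, $H^{1/2}$ and $H^1$, and that its
norm from $H^{-1/2}$ to $L^2$ and from $L^2$ to $H^{1/2}$ is $O(\tau)$. We have
\[
r_t=-\tau^{-2}r\Lambda_tr,\qquad[r,\gamma a]=-\tau^{-2}r[\Lambda,\gamma a]r.
\]
So \eqref{Lt} and \eqref{comm} give
\[
|r_t\psi|_0+|[r,\gamma a]\psi|_{1/2}\leq C\tau^{-1}|r\psi|_{1/2},\qquad
|r_t\phi|_{1/2}\leq C\tau^{-1}|r\phi|_1.
\]
By the Leibniz rule, the same bounds hold with $Q$ in place of $r$ on the left.
Thus
\begin{equation}\label{Qcomm}
\sq{Q_t\psi}_0+\sq{Q_t\phi}_{1/2}+\sq{[Q,\gamma a]\psi}_{1/2}\leq Ce.
\end{equation}

\smallskip\noindent\underline{Smoothing of $a$:}
Let $z=a^{-3/4}$, and define
\[
z_\tau=e^{\tau^{-2}\Delta_\Gamma}z,\qquad w=z_\tau^{1/3},\qquad
\beta=\gamma^{-1}w^2w_t=(3\gamma)^{-1}\pa_tz_\tau.
\]
The heat semigroup preserves pointwise bounds and is bounded on $L^4$ and on
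the spaces $H^\sigma$. At time $\sigma\leq1$ it maps $L^2$ to $L^\infty$ with
norm $O(\sigma^{-1/2})$. In particular,
$|z-z_\tau|_{L^\infty}\lesssim\tau^{-1}|z|_2$. Since the first derivatives of
$a$ are bounded in $L^4$, we have $|z|_2+|z_{tt}|_0\leq C\kappa$. Therefore
\begin{equation}\label{wb}
\begin{gathered}
|w^{\pm1}|_{5/4}\leq C_0,\qquad|\beta|_{L^\infty}\leq C_0\tau,\qquad
|w|_{3/2}+|\beta|_{L^4}\leq C,\\
|a-w^{-4}|_{L^\infty}\leq C\kappa\tau^{-1},\qquad
|\beta_t|_{L^\infty}\leq C\kappa\tau.
\end{gathered}
\end{equation}
Applying $Q$ to \eqref{ww}, we obtain
\[
(Q\psi)_t=\Lambda Q\phi+G_1,\qquad(Q\phi)_t=-\gamma w^{-4}Q\psi+G_2,
\]
where
\[
G_1=Qg_1+Q_t\psi,\qquad
G_2=Qg_2+Q_t\phi-[Q,\gamma a]\psi-\gamma(a-w^{-4})Q\psi.
\]
By \eqref{bprod} and \eqref{wb}, the last term has $H^{1/2}$ norm at most
$C(\kappa\tau^{-1}|Q\psi|_{1/2}+|Q\psi|_0)$. So \eqref{spec} and \eqref{Qcomm}
give
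\begin{equation}\label{G12}
\sq{G_1}_0+\sq{G_2}_{1/2}\leq C(\kappa e+\mathsf g).
\end{equation}

\smallskip\noindent\underline{The energy:}
Define
\begin{gather*}
\Psi=w^{-1}Q\psi-\beta Q\phi,\qquad\Xi=wQ\phi,\\
E=\int_1^\infty\bigl(\ip{\gamma\Psi}\Psi+\ip{\Lambda\Xi}\Xi\bigr)\frac{d\tau}\tau.
\end{gather*}
Functions in $H^{5/4}(\Gamma)$ are multipliers of $H^{1/2}(\Gamma)$. By
\eqref{spec} and \eqref{wb}, we have $\sq\Xi_{1/2}\simeq|\phi|_{1/2}$ and
$\sq{\beta Q\phi}_0\leq C_0|\phi|_{1/2}$. Hence $E\simeq e^2$, with constants
$C_0$.

In $\Psi_t$, the two terms $-w^{-2}w_tQ\psi$ and $\beta\gamma w^{-4}Q\psi$
cancel, by the choice of $\beta$. What remains is
\[
\Psi_t=w^{-2}\Lambda\Xi+R_1,\qquad\Xi_t=-\gamma w^{-2}\Psi+wG_2,
\]
where
\[
R_1=w^{-1}G_1-\beta G_2-\beta_tQ\phi-w^{-2}[\Lambda,w]Q\phi.
\]
We have $|\beta G_2|_0\leq|\beta|_{L^4}|G_2|_{L^4}\leq C|G_2|_{1/2}$. Together
with \eqref{comm}, \eqref{spec}, \eqref{wb} and \eqref{G12}, this gives
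\[
\sq{R_1}_0+\sq{wG_2}_{1/2}\leq C(\kappa e+\mathsf g).
\]
In the time derivative of the integrand of $E$, the terms
$\pm2\ip{\gamma w^{-2}\Psi}{\Lambda\Xi}$ cancel. The terms that contain
$\gamma_t$ and $\Lambda_t$ are bounded by $C$ times the integrand, by
\eqref{Lt}. Integrating in $\tau$, we conclude that $E$ is absolutely
continuous, with $|E'|\leq C\kappa E+C\mathsf gE^{1/2}$. The lemma follows from
Gronwall's inequality.
\end{proof}

\section{Linear systems with smooth coefficients}

We consider the system
\begin{equation}\label{lsys}
\begin{gathered}
\pa_t(\Mt U)+L(D)U=\ft+\mathsf B_1(U,X),\qquad\pa_tX=\mathsf B_2(U,X)
\quad\text{in }\Omega,\\
\pa_t(b_1P)=V\cdot\nu+b_0P\quad\text{on }\Gamma,
\end{gathered}
\end{equation}
for $U=(P,V)$ and $X$. The coefficients
$\mathsf c=(\Mt,\mathsf B_1,\mathsf B_2,b_1,b_0)$ are smooth, the
$\mathsf B_i$ are linear maps, $\Mt$ is symmetric and positive definite, and
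$b_1>0$. We write $\|\cdot\|_{k,t}$ for the norm of $H^k((0,t)\times\Omega)$.

\begin{prop}\label{smooth}
For each $\ft\in\Fs$, the system \eqref{lsys} has a unique solution
$(U,X)\in\Fs$. For $k\geq1$ it satisfies
\begin{equation}\label{tame}
\|(U,X)\|_{k,t}^2\lesssim\int_0^tG_k(\sigma)\,d\sigma,\qquad
G_k(t)=\|\ft\|_{k,t}^2+\|\mathsf c\|_{C^{k+1}}^2\|\ft\|_{1,t}^2.
\end{equation}
The constant depends only on $k$, $T$, $\|\mathsf c\|_{C^2}$ and lower bounds
for $\Mt$ and $b_1$.
\end{prop}

\begin{proof}
\underline{The estimate:}
Let $Y_k(t)=\|(U,X)\|_{k,t}^2+\|P\|_{H^k((0,t)\times\Gamma)}^2$. The energy
identity for $\int_\Omega(U\cdot\Mt U+|X|^2)+\int_\Gamma b_1P^2$ gives
\[
Y_0(t)\lesssim\int_0^t\|\ft\|_{0,\sigma}^2\,d\sigma,
\]
and hence uniqueness. All functions extend by zero to $t<0$, so interpolation
inequalities hold uniformly in $t$. For $1\leq j\leq k+1$ they give
\begin{equation}\label{interp}
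\|\mathsf c\|_{C^j}^2Y_{k+1-j}\lesssim Y_k+\|\mathsf c\|_{C^{k+1}}^2Y_0
\lesssim Y_k+G_k.
\end{equation}
We apply up to $k$ of the fields $\bar Z$ and use the same energy identity. The
commutators with the coefficients are covered by \eqref{interp}. Those with
$L(D)$ have order at most $k$. Those with $\nu$ are traces of derivatives of
$V$ of order at most $k-1$. With $B'=(\Mt U)'$, we also have
$\pa_t\curl B'=\curl(\ft+\mathsf B_1(U,X))'$. Integrating in time, we get
\[
e_k:=\sum_{j\leq k}\bigl(\|\bar Z^jU\|_0^2+|\bar Z^jP|_0^2\bigr)+\tn X_k^2
+\tn{(U,\ft,\curl B')}_{k-1}^2\lesssim Y_k+G_k.
\]
The equation determines $DP$ and $\Div V$. If $\mathsf H$ is the lower right
block of $\Mt$, then the map $w\mapsto(\nu\cdot w,\nu\times\mathsf Hw)$ is
injective. Near $\Gamma$, the normal derivative of $U$ is therefore a linear
combination of $\bar ZU$, $\curl B'$, $U$, $X$ and $\ft$. We differentiate this
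relation $k-1$ times, use induction on the number of normal derivatives, and
interpolate as in \eqref{interp}. The result is
\[
Y_k(t)\lesssim\int_0^te_k+\|\mathsf c\|_{C^{k+1}}^2\bigl(Y_0(t)+\|\ft\|_{0,t}^2\bigr)
\lesssim\int_0^t(Y_k+G_k).
\]
Gronwall's inequality gives \eqref{tame}.

\smallskip\noindent\underline{Existence:}
First suppose that $\mathsf B_1=0$, so that only $U$ has to be found. On
$L^2(\Omega,\R^4)\times L^2(\Gamma)$, define
\[
\mathbf A(P,V,P|_\Gamma)=(\Div V,DP,-V\cdot\nu),
\]
with domain given by $P\in H^1$, $\Div V\in L^2$ and $V\cdot\nu\in L^2(\Gamma)$.
This operator is densely defined and skew-symmetric. The Lax--Milgram theorem,
applied to the form $\int_\Omega(DP\cdot Dw+Pw)+\int_\Gamma Pw$, shows that
$1\pm\mathbf A$ are onto. So $\mathbf A$ is skew-adjoint. With
$\mathbf U=(U,P|_\Gamma)$, the system reads
\[
\pa_t\bigl(\operatorname{diag}(\Mt,b_1)\mathbf U\bigr)+\mathbf A\mathbf U=(\ft,b_0P).
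\]
Replacing $\mathbf A$ by its bounded spectral truncations gives linear ordinary
differential equations. Since $\mathbf A$ does not depend on time, the energy
identity bounds all time derivatives of their solutions uniformly. A weak limit
is a solution that is smooth in $t$ with values in the domain of $\mathbf A$,
and that vanishes to infinite order at $t=0$.

Suppose that $U$ is smooth in $t$ with values in $H^j(\Omega)$. The equations
then give $P\in H^{j+1}(\Omega)$, $\Div V\in H^j(\Omega)$ and
$V\cdot\nu\in H^{j+1/2}(\Gamma)$. Also $\curl B'=\int_0^t\curl\ft'$ is smooth,
so $\curl(\mathsf HV)\in H^j(\Omega)$. For a smooth positive definite
$\mathsf H$ on a smooth domain, these three conditions on $V$ imply
$V\in H^{j+1}(\Omega)$ \cite{We}. The same applies to the time derivatives. By
induction, $U\in\Fs$.

For general $\mathsf B_1$, we treat $\mathsf B_1(U,X)$ as a source and iterate.
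By \eqref{tame}, the squared $H^k$ norm of the $j$th difference of iterates is
at most $C_k^{j+1}/j!$. The iteration therefore converges in $\Fs$.
\end{proof}

\end{document}
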